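\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Teo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\tA}{\widetilde A}
\newcommand{\tO}{\widetilde O}
\newcommand{\bN}{\overline N}
\newcommand{\wa}{w_{\rm app}}
\renewcommand{\Re}{\mathrm{Re}\,}

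\begin{document}

\title[Failure of almost global existence for quasi-linear KG]{Failure of almost global existence for quasi-linear Hamiltonian Klein-Gordon equations on nearly flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small solutions of Hamiltonian Klein-Gordon equations on a compact manifold are known to be almost global, for almost every mass, when the equation is semi-linear or the manifold is a sphere. We prove that this is false for quasi-linear equations on general manifolds. On $\T^d$, $d\geq4$, we construct analytic metrics arbitrarily close to the flat one, and analytic Hamiltonian nonlinearities, with the following property. For \emph{every} mass in a prescribed interval $(0,m_*]$ and every $s$, some smooth data of size $\e$ in $H^{s+1}\times H^s$ produce a singularity before the time $C\e^{-1}\log(1/\e)$. This time scale is optimal: on any compact manifold, for almost every mass, all small and regular solutions exist for a time $c\,\e^{-1}\log(1/\e)$.
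\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the lifespan of small solutions of quasi-linear Hamiltonian Klein-Gordon equations on a compact Riemannian manifold $(M,g)$ of dimension $d$, without boundary. The Cauchy problem is
\begin{equation}\label{KG}\tag{KG}
\left\{\begin{aligned}
&\pa_{tt}\psi-\Delta_g\psi+m\psi+f(\psi)=0\,,\\
&\psi(0)=\psi_0\,,\qquad \pa_t\psi(0)=\psi_1\,,
\end{aligned}\right.
\end{equation}
where $\psi$ is real valued, $m>0$, and
\[
f(\psi)=-{\rm div}_g\big((\pa_\xi F)(x,\psi,d\psi)\big)+(\pa_\psi F)(x,\psi,d\psi)\,.
\]
The density $F(x,\psi,\xi)$ is smooth and vanishes at order three at $(\psi,\xi)=0$. The Hamiltonian is the integral of $\frac12\big((\pa_t\psi)^2+|d\psi|_g^2+m\psi^2\big)+F$.

Let $T_s(\e)$ be the supremum of the times $T$ such that \eqref{KG} has a solution in $C^2([0,T]\times M)$ for all smooth data satisfying
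\begin{equation}\label{data}
\|\psi_0\|_{H^{s+1}}+\|\psi_1\|_{H^s}\leq\e\,.
\end{equation}
For $s$ large the local theory gives $T_s(\e)\gtrsim\e^{-1}$. One speaks of \emph{almost global existence} if for every $r$ there is $s$ such that $T_s(\e)\geq\e^{-r}$ for $\e$ small.

\medskip
{\bf Historical introduction.}
For semi-linear equations, almost global existence for almost every mass was proved in dimension one by Bambusi \cite{Bam} and Bambusi-Gr\'ebert \cite{BG}, on Zoll manifolds by Bambusi-Delort-Gr\'ebert-Szeftel \cite{BDGS}, and on flat tori by Bernier-Faou-Gr\'ebert \cite{BFG}. Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} then proved it on \emph{every} compact manifold. In the semi-linear case the geometry therefore plays no role.

For quasi-linear Hamiltonian equations, Delort obtained almost global existence for almost every mass on the circle \cite{Del12} and on spheres \cite{Del15}. On the flat torus $\T^d$, Delort-Szeftel \cite{DS} reached the time $\e^{-2}$ for quadratic nonlinearities. Feola-Gr\'ebert-Iandoli \cite{FGI}, whose paper is our starting point, reached $\e^{-8/3+}$ in dimension $d\geq3$ for quasi-linear perturbations of cubic equations. These results raise the question whether the theorem of \cite{BBGI} has a quasi-linear counterpart.

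Several quasi-linear dispersive models are known to transfer energy to high frequencies. This was shown by Maspero-Murgante \cite{MM} for a fractional Schr\"odinger equation, by Langella-Maspero-Murgante-Terracina \cite{LMMT} for water waves with a resonant vorticity, and by Cacchi\`o-Giuliani-Iandoli-Scandone \cite{CGIS} for the Schr\"odinger equation of \cite{FGI} without potential. In these works the linear frequencies are resonant, and the solutions stay smooth while their high Sobolev norms grow.

\medskip
{\bf Statement of the main results.}
We answer the above question in the negative. On $\T^d=(\R/2\pi\mathbb Z)^d$ we write $\pa_1=\pa_{x_1}$ and consider densities of the form
\begin{equation}\label{F}
F=\tfrac12A(x,\psi)(\pa_1\psi)^2+\tfrac13(\pa_1\psi)^3\,,\qquad
A(x,\psi)=b(x)\sin\psi+B(x)\sin^2\psi\,.
\end{equation}

\begin{Teo}[{\bf Breakdown for every mass}]\label{main}
Let $d\geq4$, $m_*>0$, and let $\mathcal U$ be a $C^\infty$ neighbourhood of the standard flat metric of $\T^d$. There exist a real analytic metric $g\in\mathcal U$ and real trigonometric polynomials $b,B$ such that the following holds for \eqref{KG} with the density \eqref{F}. For every $m\in(0,m_*]$ and every $s\geq0$ there are $C,\e_0>0$ such that, for any $0<\e\leq\e_0$, some smooth datum satisfying \eqref{data} has no solution in $C^2([0,T]\times\T^d)$ with
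\[
T=C\e^{-1}\log(1/\e)\,.
\]
\end{Teo}

The next theorem shows that this time scale cannot be lowered.

\begin{Teo}[{\bf Lower bound on any manifold}]\label{lower}
For any $(M,g)$ there is a set $\mathcal Z\subset(0,\infty)$ of zero Lebesgue measure with the following property. For $m\notin\mathcal Z$, any $F$ and any integer $s>d/2+2$, there is $c>0$ such that $T_s(\e)\geq c\,\e^{-1}\log(1/\e)$ for $\e$ small.
\end{Teo}

\medskip
{\bf Comments on the results.}
For the equations of Theorem \ref{main}, almost every $m\in(0,m_*]$ and every large integer $s$, we obtain
\[
T_s(\e)\asymp\e^{-1}\log(1/\e)\,.
\]
This is therefore the optimal lifespan valid on all compact manifolds. The Hamiltonian structure, a generic mass and arbitrarily high regularity together gain only a logarithm over the local theory. For the same metrics, semi-linear equations have almost global solutions by \cite{BBGI}.

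The main point of Theorem \ref{main} is that a single pair $(g,F)$ works for a whole interval of masses, so that removing a null set of masses does not help. The metric and the nonlinearity are designed for this purpose, and $f$ is quadratic and depends on $x$. We make no claim about flat or generic metrics, or about dimensions $2$ and $3$. Theorem \ref{lower} is elementary. It uses one step of normal form with a loss of derivatives, a device which goes back at least to \cite{DS}.

\medskip
{\bf Ideas of the proof.}
The solution is a low frequency wave of size $\e$ plus a much smaller short pulse. The wave compresses the pulse at an exponential rate $\gamma\asymp\e$ until the pulse breaks. Amplification of frequencies by a time dependent speed is a known mechanism: see Colombini-Rauch \cite{CR} for linear wave equations, and \cite{MM,LMMT}, where the speed is generated by low modes of the solution itself.

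\textsc{A resonance for every mass.}
We need a geodesic whose velocity is, in suitable angles, the vector $(\sqrt{\lambda_j+m})_{j=1,2,3}$ of three linear frequencies. For a flat metric this vector has length one for finitely many $m$ only. However, it has length one \emph{for all} $m$ with respect to an indefinite quadratic form. In Section \ref{sec:res} we reverse the sign of this form in one direction, which depends on a fourth coordinate $y$. This gives a Riemannian metric with a resonant geodesic at a height $y_0(m)$, for every $m$.

\textsc{A wave front without caustics.}
The low frequency wave is an exact solution with finitely many parameters. In Section \ref{sec:rays} we average the equations of the rays, and we choose the parameters so that a front neither focuses nor spreads while its frequency grows.

\textsc{The pulse and its wake.}
In Section \ref{sec:app} we build a pulse on this front by nonlinear geometric optics, in the spirit of \cite{HK,AR}. The pulse leaves a wake which may be amplified in turn, so the approximation has limited accuracy. We therefore choose $b$ so that $\gamma$ is within one percent of the largest possible rate, and we prove energy estimates with this rate in Section \ref{sec:energy}. The use of an almost maximal growth rate is familiar in nonlinear instability theory, see \cite{Gre}.

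\textsc{Breakdown.}
We stop the approximation just before the profile breaks. In Section \ref{sec:proof} we exclude any $C^2$ continuation by a test function argument, a method due to John \cite{John} and Sideris \cite{Sid} in this context.

\section{Resonances and small divisors}\label{sec:res}

\subsection{Resonant metrics}
We construct the example on $\T^4$, with coordinates $x=(x',y)\in\T^3\times\T$, and we denote by $\mathbf e_1$ the first basis vector. We fix a small absolute constant $\eta>0$. The constants in $O(\eta)$ and $O(\eta^2)$ are always absolute. We also fix integers
\[
n_1=1\,,\qquad n_2=2\,,\qquad n_0=3\,,\qquad n_3\geq\eta^{-2}\,.
\]

\begin{lemma}\label{lem:metric}
There are an integer $K$, an invertible $3\times3$ matrix $\mathbf k$ with integer entries, and an analytic metric $g=g_y(dx',dx')+dy^2$ in $\mathcal U$, with constant determinant, such that the following holds. Set
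\[
\vartheta:=\mathbf kx'\,,\qquad \Omega_j:=(K^2n_j^2+m)^{1/2}\,,\quad j=0,1,2,3\,.
\]
There are $y_0\in[0,\pi/6]$, $v\in\R^3\times\{0\}$ and $I\in(\R\setminus\{0\})^3$, depending smoothly on $m\in[0,m_*]$, such that, with $\xi_*:=K^{-1}I\cdot d\vartheta$:

\noindent$(i)$ $d\vartheta_j(v)=\Omega_j$ for $j=1,2,3$;

\noindent$(ii)$ $g^{-1}\xi_*=v+O(|y-y_0|^2)$ and $|\xi_*|_g^2=1+O(|y-y_0|^4)$;

\noindent$(iii)$ $g$, $v$, $\xi_*$ are $\eta$-close to the flat metric, $\mathbf e_1$, $dx_1$ respectively. The ratios $I_1/I_3$, $I_2/I_3$ and $\Omega_j/\Omega_3$, $j\leq2$, are $O(\eta^2)$, and $K/I_3=\Omega_3(1+O(\eta))$.
\end{lemma}

\begin{proof}
For $|\mu|\leq1/2$ define
\[
\omega(\mu):=\big((n_j^2+\mu)^{1/2}\big)_{j=1,2,3}\,,\qquad Q:=(n_3^2-7)^{-1}{\rm diag}(1,-2,1)\,.
\]
Then $Q(\omega,\omega)=1$, $Q(\omega,\omega')=0$ and $Q(\omega',\omega')>0$. Since $Q$ has signature $(2,1)$, there is an analytic vector $\mathbf n(\mu)$, $Q$-orthogonal to $\omega$ and $\omega'$, with $Q(\mathbf n,\mathbf n)=-1$. Define $G(\mu)$ by
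\[
G(\mu)^{-1}:=Q^{-1}+2\,\mathbf n(\mu)\otimes\mathbf n(\mu)\,.
\]
In the basis $\omega,\omega',\mathbf n$ one sees that $G$ is positive definite, $\det G=|\det Q|$ and $G(\omega,\omega)=1$. Moreover
\begin{equation}\label{oscul}
G(\tilde\mu)^{-1}Q\omega(\mu)=\omega(\mu)+2Q\big(\mathbf n(\tilde\mu),\omega(\mu)\big)\mathbf n(\tilde\mu)\,,
\qquad Q\big(\mathbf n(\tilde\mu),\omega(\mu)\big)=O(|\mu-\tilde\mu|^2)\,.
\end{equation}
Choose a real matrix $\mathbf O$ with first column $\omega(0)$ and $\mathbf O^TG(0)\mathbf O={\rm Id}$. For $K$ large let $\mathbf k$ be obtained by rounding the entries of $K\mathbf O$, and set
\[
g:=K^{-2}\,G(K^{-1}\sin y)(d\vartheta,d\vartheta)+dy^2\,.
\]
As $K\to\infty$ this metric tends to the flat one in $C^\infty$. For $K\geq2m_*$ put
\[
\mu=m/K^2\,,\qquad \sin y_0=m/K\,,\qquad v=(K\mathbf k^{-1}\omega(\mu),0)\,,\qquad I=Q\omega(\mu)\,.
\]
Item $(i)$ is immediate, $(ii)$ follows from \eqref{oscul}, and $(iii)$ holds for $K$ large.
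\end{proof}

We now define the nonlinearity. Let $b_3$ be a Fej\'er mean of the function ${\rm sign}(\cos)$. It is a finite combination of cosines of odd frequency and $|b_3|\leq1$. We take its degree so large that its first coefficient is $\beta_3=4/\pi+O(\eta)$. We set $\beta_1:=\eta$, $\beta_2(y):=\eta(2+\sin y)$ and
\begin{equation}\label{bB}
b:=\beta_1\cos\vartheta_1+\beta_2(y)\cos\vartheta_2+b_3(\vartheta_3)\,,\qquad B:=B_0(3-4\cos2\vartheta_3)\,.
\end{equation}
The large constant $B_0$ is chosen in Lemma \ref{lem:tuning}, independently of $m$.

\subsection{Non-resonance conditions for three waves}
This subsection is used only for Theorem \ref{lower}. Let $\lambda_j$ be the eigenvalues of $-\Delta_g$ on an arbitrary $(M,g)$, and $\Lambda_j=(\lambda_j+m)^{1/2}$.

\begin{lemma}\label{lem:div}
For almost every $m>0$ and all large integers $N$ one has
\[
|\Lambda_l^2-(\Lambda_i\pm\Lambda_j)^2|\gtrsim N^{-6d-6}\qquad\text{for all $l$ and all }\lambda_i,\lambda_j\leq N^2\,.
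\]
\end{lemma}

\begin{proof}
Only $\lambda_l\leq5N^2$ matters, which leaves $O(N^{3d})$ triples by Weyl's law. The product of the two quantities corresponding to the signs $\pm$ is a quadratic polynomial in $m$ with leading term $-3m^2$. Its modulus is thus smaller than $N^{-6d-4}$ on a set of measure $O(N^{-3d-2})$. Each factor is $O(N^2)$, so the Borel-Cantelli lemma concludes.
\end{proof}

\section{Functional setting}\label{sec:fun}

{\bf Notation.}
We write $\pa$ for any derivative in $(t,x)$ and, at a fixed time,
\[
[w]_k:=\|w\|_{H^{k+1}}+\|\pa_tw\|_{H^k}\,,\qquad
\|w\|_{\mathcal C^2}:=\|w\|_{L^\infty}+\|\pa w\|_{L^\infty}+\|\pa\pa_xw\|_{L^\infty}\,.
\]
The construction involves a large integer $\nu$, chosen after $g,F,m,s$. The parameter $\e$ is then taken small. The constants in $O(\cdot)$, $\lesssim$, $\asymp$ and those denoted by $C$ may depend on $g,F,m$ and on the number of derivatives, but not on $\e$ or $\nu$. We write $\lesssim_\nu$ when dependence on $\nu$ is allowed, and
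\[
X\preceq Y\qquad\text{if}\qquad X\lesssim_\nu\e^{-C}Y\quad\text{with $C$ independent of }\nu\,.
\]
On $\T^4$, with $x_\perp=(x_2,x_3,x_4)$, we shall use the interpolation inequalities
\begin{equation}\label{agmon}
\|w\|_{L^\infty}^2\lesssim\|w\|_{H^1}\|w\|_{H^3}\,,\qquad
\|w\|_{L^2_{x_\perp}L^\infty_{x_1}}^2\lesssim\|w\|_{L^2}\|w\|_{H^1}\,.
\end{equation}

\medskip
{\bf Low frequency solutions.}
For $j=1,2,3$ let $u_j(y)$ be a complex solution of $u_j''=-K^2n_j^2u_j$. These functions are parametrized by $\alpha:=(u_j(y_0),u_j'(y_0))_j\in\C^6$. For $\alpha_0\in\R$ set
\begin{equation}\label{u}
u(t,y):=\sum_{j=1}^3\Re\big(u_j(y)e^{-\ii\Omega_jt}\big)+\alpha_0\cos(Kn_0(y-y_0))\cos(\Omega_0t)\,.
\end{equation}
Since $\det g$ is constant and $\pa_1u=0$, the function $\e u$ solves \eqref{KG} exactly. Put
\[
a(t,x):=A(x,\e u)\,,\qquad \tA(t,x,w):=A(x,\e u+w)-a(t,x)\,.
\]
Then $\psi=\e u+w$ solves \eqref{KG} if and only if
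\begin{equation}\label{eqw}
Lw=\cN(w)\,,
\end{equation}
where
\begin{align*}
L&:=\pa_{tt}+\cA(t)\,,\qquad \cA(t):=-\Delta_g+m-\pa_1\,a\,\pa_1\,,\\
\cN(w)&:=\pa_1\big((\pa_1w)^2+\tA\,\pa_1w\big)-\tfrac12\tA_w(\pa_1w)^2=\fa(w)\pa_1^2w+\cN_1(w)\,,\\
\fa(w)&:=2\pa_1w+\tA\,,\qquad \cN_1(w):=\tfrac12\tA_w(\pa_1w)^2+\tA_{x_1}\pa_1w\,.
\end{align*}
All derivatives of $\tA$ are bounded, and $|\tA|\lesssim|w|$ for all $w\in\R$.

\medskip
{\bf Local theory.}
We use the following classical facts, see \cite{Kato} and \cite[Section 6.4]{Hor}. Smooth data with $\psi_0$ small in $C^1$ generate a smooth solution of \eqref{KG}. It can be continued as long as $\psi$ stays small in $C^1$ and $[\psi]_k$ stays bounded for an integer $k>d/2+1$. For \eqref{eqw}, on a time interval $[t_0,t]$ of length at most one, the tame energy estimate reads
\begin{equation}\label{tame}
\sup_{[t_0,t]}\|w\|_{\mathcal C^2}\leq\e^2\qquad\Longrightarrow\qquad [w(t)]_k\lesssim[w(t_0)]_k\,,\quad k\geq0\,.
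\end{equation}

\begin{lemma}[{\bf Uniqueness}]\label{lem:uniq}
Let $\mathcal D\subset\{t\geq t_0\}$ be a compact region with piecewise smooth boundary. Let $w\in C^2(\mathcal D)$ and $w^\flat\in C^\infty(\mathcal D)$ solve \eqref{eqw} with the same Cauchy data on $\mathcal D\cap\{t=t_0\}$. Assume that $\fa(w^\flat)$ is small, and that on the other faces of $\mathcal D$ the outer conormal is timelike for $L-\fa(w^\flat)\pa_1^2$ and lies in the same half cone as $dt$. Then $w=w^\flat$ in $\mathcal D$.
\end{lemma}

\begin{proof}
The difference $e=w-w^\flat$ satisfies
\[
(L-\fa(w^\flat)\pa_1^2)e=(\fa(w)-\fa(w^\flat))\pa_1^2w+\cN_1(w)-\cN_1(w^\flat)\,.
\]
The right hand side is bounded by $|e|+|\pa_1e|$ times a constant depending on $w$. The energy inequality in $\mathcal D$ gives $e=0$.
\end{proof}

No smallness or hyperbolicity is required of $w$ in this lemma.

\section{Normal form of the rays}\label{sec:rays}

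The rays of $L$ are the integral curves of the Hamiltonian $H(t,x,\xi):=(|\xi|_g^2+a\,\xi_1^2)^{1/2}$. Complete $v$ to a basis $v,\mathbf v_1,\mathbf v_2,\mathbf v_3=\pa_y$ which is orthonormal for $g$ at $y=y_0$. We introduce moving coordinates by
\[
x=(0,y_0)+(t+X)v+\sum_{i=1}^3z_i\mathbf v_i\,,\qquad \xi=r\,(dX-p\cdot dz)\,,\quad r>0\,.
\]
Thus $dX=\xi_*$, $z_3=y-y_0$ and $\vartheta_j=\sigma_j+\Omega_jt$. The $\sigma_j$ are linear forms in $(X,z_1,z_2)$, with $I\cdot\sigma=KX$.

The new Hamiltonian $H-v\cdot\xi$ has the form $r\,h(t,Y)$ with $Y=(X,z,p)$. Its equations are
\begin{equation}\label{contact}
\dot X=h-p\cdot h_p\,,\qquad \dot z=-h_p\,,\qquad \dot p=h_z+h_Xp\,,\qquad \dot r=-h_Xr\,.
\end{equation}
We expand $h=h_0+\e h_1+\dots$. The function $h_0$ does not depend on $(t,X)$, and Lemma \ref{lem:metric}$(ii)$ gives
\begin{equation}\label{h0}
h_0=\tfrac12|p|^2+O(|Y|^3)\,,\qquad \pa_ph_0(z,0)=O(z_3^2)\,.
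\end{equation}
Moreover $h_1=\mathtt m\,bu$, where $\mathtt m(z,p):=\xi_1^2/(2r|\xi|_g)$. One has $\mathtt m(z,0)=\mathtt m_0+O(z_3^4)$ with $\mathtt m_0=\frac12+O(\eta)$. We denote by $\langle\cdot\rangle$ the mean value in $t$ at fixed $Y$.

\subsection{Averaging}

\begin{lemma}\label{lem:aver}
Fix $m$ and a bounded set of parameters $(\alpha,\alpha_0)$. Near $Y=0$ there is a homogeneous canonical transformation, smooth in $(\e,\alpha,\alpha_0)$ and in the angles $\Omega_jt$, and equal to the identity for $\e=0$, which conjugates $rh$ to $r(\bar h+h^{\rm rem})$. The derivatives of $h^{\rm rem}$ in $Y$ of order at most two are $O((\e+|Y|)^{40})$. The function $\bar h$ is independent of $t$ and
\[
\bar h=h_0+\e\,\mathtt m\langle bu\rangle+\e^2\big(\mathtt m\langle Bu^2\rangle+\tilde h_2\big)+O(\e^3)\,.
\]
Here $\tilde h_2$ is a quadratic form in $(\alpha,\alpha_0)$ whose coefficients do not depend on $B$ and are bounded in $C^\infty$ uniformly in $m\in(0,m_*]$.
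\end{lemma}

\begin{proof}
Let $\mathcal V_0$ be the vector field in $Y$ defined by \eqref{contact} with $h=h_0$. By \eqref{h0} it vanishes at $0$ and its linear part is $-p\cdot\pa_z$. So it acts nilpotently on Taylor polynomials of degree $42$, and $\ii\Omega+\mathcal V_0$ is invertible on them for every $\Omega\neq0$.

We treat the orders $\e^j$, $j=1,\dots,42$, successively. The coefficient $k_j(t,Y)$ of $\e^j$ is a finite sum of exponentials $e^{\ii\Omega t}$ with smooth coefficients. Hence we can solve
\[
\pa_t\chi_j+\mathcal V_0\chi_j=\langle k_j\rangle-k_j+O(|Y|^{43})\,.
\]
The time one flow of $\e^jr\chi_j$, at frozen $t$, leaves the lower orders unchanged and replaces $k_j$ by $\langle k_j\rangle+O(|Y|^{43})$. We set $\bar h=h_0+\sum_j\e^j\langle k_j\rangle$. Only finitely many frequencies $\Omega$ occur, so no condition on $m$ is needed.

Since $a=\e bu+\e^2Bu^2+O(\e^3)$, the function $B$ enters $k_2$ only through $\mathtt mBu^2$. The rest of $k_2$ is built from $h_0$, $h_1$ and $\chi_1$. The nonzero frequencies of $h_1$ are of the form $\pm\Omega_i\pm\Omega_j$ or $\pm\Omega_i+l\Omega_3$. They are bounded away from zero uniformly in $m$, which gives the bound on $\tilde h_2$.
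\end{proof}

\subsection{Choice of the parameters}
Set $\mathtt f_j:=\beta_ju_j$. Since $\Omega_1<\Omega_2<\Omega_0<\Omega_3$, formulas \eqref{bB} and \eqref{u} give
\begin{equation}\label{mean}
\langle bu\rangle=\frac12\sum_{j=1}^3\Re\big(\mathtt f_j(y)e^{\ii\sigma_j}\big)\,.
\end{equation}
Let $\alpha^*$ be the value of $\alpha$ for which
\[
\mathtt f_j(y_0)=\ii\beta_3I_j/I_3\,,\qquad \mathtt f_j'(y_0)=0\,,\qquad j=1,2,3\,.
\]
For this value $u_3=\ii\cos(Kn_3(y-y_0))$, while $u_1$ and $u_2$ are $O(\eta)$ uniformly in $y$.

\begin{lemma}\label{lem:tuning}
There is $B_0$ such that, for every $m\in(0,m_*]$ and $\e$ small, one can find $\alpha=\alpha^*+O(\e)$, $\alpha_0\in[1/2,2]$ and a polynomial $\varphi(z)=O(\e)$ of degree at most two, with $\varphi(0)=0$, such that
\begin{equation}\label{tuned}
\bar h(\varphi,z,\nabla\varphi)=O(|z|^3)\,,\qquad \bar h_p(\varphi,z,\nabla\varphi)=\Sigma z+O(|z|^2)\,,\quad \Sigma^T=-\Sigma\,.
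\end{equation}
Moreover
\begin{equation}\label{gamma}
\gamma:=-\bar h_X(0,0,\nabla\varphi(0))=\e\,\Omega_3\big(\pi^{-1}+O(\eta)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The second condition in \eqref{tuned} asks that the value at $z=0$ of $\bar h_p(\varphi,z,\nabla\varphi)$, and the symmetric part of its derivative, vanish. By \eqref{h0} and the implicit function theorem this determines $\varphi=O(\e)$ as a smooth function of $(\e,\alpha,\alpha_0)$. One has $\nabla\varphi(0)=-\e\,\mathtt m_p(0)\langle bu\rangle(0)+O(\e^2)$.

Let $j^2$ denote the Taylor polynomial of degree two at $z=0$, functions of $(X,z)$ being restricted to $X=0$. We must solve $\cJ=0$, where
\[
\cJ:=j^2\big[\bar h(\varphi,z,\nabla\varphi)\big]=\e\cJ_1(\alpha)+\e^2\cJ_2(\alpha,\alpha_0)+O(\e^3)\,.
\]
By \eqref{h0} the term $\pa_ph_0(z,0)\cdot\nabla\varphi$ contributes only a multiple of $z_3^2$. Hence, for some constant $c_1$,
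\begin{align*}
\cJ_1&=\mathtt m_0\,j^2\langle bu\rangle+c_1\langle bu\rangle(0)\,z_3^2\,,\\
\cJ_2&=\mathtt m_0\,j^2\langle Bu^2\rangle+\widetilde{\cJ}_2\qquad\text{modulo multiples of }z_3^2\,.
\end{align*}
The quadratic map $\widetilde{\cJ}_2$ is independent of $B$ and bounded uniformly in $m$. Since $I\cdot\sigma=0$ on $X=0$, formula \eqref{mean} gives $\cJ_1(\alpha^*)=0$.

\smallskip
\noindent{\bf Step 1: the range of $\cJ_1$.}
On $X=0$ the forms $\sigma_1,\sigma_2,\sigma_3$ are pairwise independent, because no $I_j$ vanishes. A basis of the polynomials of degree at most two in $z$ is therefore
\[
1,\ \sigma_1^2,\ \sigma_2^2,\ \sigma_3^2,\qquad \sigma_1,\ \sigma_2,\ z_3\sigma_1,\ z_3\sigma_2,\ z_3,\ z_3^2\,.
\]
Let $\fl$ be the linear form with $\fl(1)=1$, $\fl(\sigma_j^2)=2$, and $\fl=0$ on the last six elements.

The complex numbers $\mathtt f_j(y_0),\mathtt f_j'(y_0)$ are free, and $\mathtt f_j''=2(\beta_j'/\beta_j)\mathtt f_j'+\varrho_j\mathtt f_j$ with $\varrho_j$ real. The choices $(\mathtt f_j,\mathtt f_j')(y_0)=(\ii,0)$, $(0,\ii)$, $(0,1)$, $(1,0)$ give, up to nonzero factors, the values
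\[
\sigma_j\,,\qquad z_3\sigma_j\,,\qquad z_3+(\beta_j'/\beta_j)(y_0)\,z_3^2\,,\qquad 1-\tfrac12\sigma_j^2+{\rm const}\cdot z_3^2
\]
of the real linear map $\cJ_1$. Since $\beta_1'=0$ and $\beta_2'(y_0)\neq0$, the range of $\cJ_1$ is exactly $\ker\fl$.

\smallskip
\noindent{\bf Step 2: the missing direction.}
For $\alpha=\alpha^*$ one has
\[
B_0^{-1}\langle Bu^2\rangle=\frac32\Big(\sum_{j=1}^3|u_j|^2+\alpha_0^2\cos^2(Kn_0z_3)\Big)+|u_3|^2\cos2\sigma_3\,.
\]
As $\fl(j^2\cos2\sigma_3)=-3$, we get
\[
\fl\,\cJ_2(\alpha^*,\alpha_0)=\tfrac32\mathtt m_0B_0\big(\alpha_0^2-1+|u_1(y_0)|^2+|u_2(y_0)|^2\big)+\fl\,\widetilde{\cJ}_2(\alpha^*,\alpha_0)\,.
\]
For $B_0$ large, independently of $m$, this polynomial in $\alpha_0$ has a simple root in $(1/2,2)$.

Write $\alpha=\alpha^*+\e\tilde\alpha$. The function $\e^{-2}\cJ$ is smooth, and at $\e=0$ it equals $\cJ_1(\tilde\alpha)+\cJ_2(\alpha^*,\alpha_0)$. By the two steps, this map of $(\tilde\alpha,\alpha_0)$ has a zero at which it is a submersion. The implicit function theorem gives a zero of $\cJ$ for $\e$ small.

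Finally \eqref{mean} and $I\cdot\sigma=KX$ yield $\gamma=\frac12\e\,\mathtt m_0\beta_3K/I_3+O(\e^2)$, which is \eqref{gamma}.
\end{proof}

From now on $B_0,\alpha,\alpha_0$ are those of Lemma \ref{lem:tuning}.

\subsection{The wave front}

\begin{proposition}\label{prop:front}
Let $\ell:=\e^{20}$. There is a smooth family of rays $(x(t,z),\xi(t,z))$, defined for $0\leq t\leq\e^{-2}$ and $z\in\R^3$, $|z|\leq\ell$, such that:

\noindent$(i)$ $\xi\cdot\pa_zx=0$, $\ \xi/\xi_1=dx_1+O(\eta)$ and $\xi_1\asymp e^{\gamma t}$;

\noindent$(ii)$ $\pa_zx_\perp$ is within $O(\eta)$ of an orthogonal matrix depending only on $t$;

\noindent$(iii)$ the derivatives of $x$ and $\log\xi_1$ of order $k\geq1$ in $(t,z)$ are $O(\e^{-10k})$.
\end{proposition}

\begin{proof}
We work in the variables of Lemma \ref{lem:aver} and set
\[
\tilde Y=(\tilde X,z,\tilde p):=(X-\varphi(z),z,p-\nabla\varphi(z))\,.
\]
This is induced by a change of the space variables, so the equations keep the form \eqref{contact}. By \eqref{tuned} they read $\frac{d}{dt}\tilde Y=\mathbf A\tilde Y+\mathbf F(t,\tilde Y)$, where all derivatives of $\mathbf F$ are bounded and
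\[
|\mathbf F|\lesssim|\tilde Y|^2+\e^{40}\,,\qquad|\pa_{\tilde Y}\mathbf F|\lesssim|\tilde Y|+\e^{40}\,.
\]
In the order $(\tilde X,\tilde p,z)$ the matrix $\mathbf A$ is bounded and lower triangular, with diagonal blocks $-\gamma$, $-\gamma-\Sigma$, $-\Sigma$. Since $\Sigma$ is skew-symmetric and $\gamma>0$, we have
\[
\|e^{t\mathbf A}\|\lesssim(1+t)^2\lesssim\e^{-4}\,,\qquad0\leq t\leq\e^{-2}\,.
\]

Consider the solutions with $\tilde Y(0)=(0,z,0)$, $|z|\leq\ell$, and $r(0)=1$. By Duhamel's formula and a bootstrap, $|\tilde Y(t)|\lesssim\e^{16}$. By the same formula, the linearized flow along them from $t'$ to $t\geq t'$ is $e^{(t-t')\mathbf A}+O(\e^6)$. In particular
\[
\pa_z\tilde Y(t)=(0,e^{-t\Sigma},0)+O(\e^6)\,,\qquad \dot r/r=\gamma+O(\e^{16})\,.
\]
The $k$-th derivatives of $\tilde Y$ in $z$ solve the linearized equation, with a source made of products of at least two lower order derivatives. By induction they are $O(\e^{6-10k})$. Derivatives in $t$, and those of $\log r$, are then read from \eqref{contact}.

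The Liouville form $\xi\cdot dx=r(d\tilde X-\tilde p\cdot dz)$ vanishes on the initial manifold, and homogeneous canonical maps preserve it. Hence $\xi\cdot\pa_zx=0$. The other claims follow because all the changes of variables are $O(\e)$-close to the identity in $C^\infty$.
\end{proof}

\section{Approximate solutions}\label{sec:app}

\subsection{The profile equation}
Let $\Gamma:=\e^{-24}$. By Proposition \ref{prop:front}$(ii)$ we can use the coordinates $(t,z,\rho)$ defined by
\[
x=x(t,z)+\rho\,\mathbf e_1\,,\qquad|z|\leq\ell\,,\quad|\rho|\leq1\,.
\]
In them $\pa_1=\pa_\rho$. The Jacobian $J(t,z)$ and the function $c(t,z):=H/\xi_1$, evaluated on the rays, are $1+O(\eta)$. By Proposition \ref{prop:front}$(i)$ and Euler's identity $\xi\cdot\pa_tx=H$, we have
\begin{equation}\label{drho}
d\rho=\xi_1^{-1}\,\xi\cdot dx-c\,dt\,.
\end{equation}
For constants $N_0,\delta>0$ define
\[
N(t,z):=N_0\,\xi_1(t,z)\,,\qquad q:=(Jc)^{-1/2}\,,\qquad\varsigma:=\delta qN^2/c\,,\qquad\theta:=N\rho\,.
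\]

\begin{lemma}\label{lem:profile}
If $w=\delta q\,W(t,z,\theta)$, then $Lw-\cN(w)=-2c\,\delta qN\,\cB(W)$, where
\begin{align}
\cB(W)&:=W_{t\theta}+\tfrac12\varsigma\,(W_\theta^2)_\theta+N^{-1}\cM W+\cH(W)\,,\label{B}\\
\cH(W)&:=\frac N{2c}\big(\tA\,W_\theta\big)_\theta-\frac{\delta qN}{4c}\tA_wW_\theta^2\,.\label{H}
\end{align}
Here $\cM$ is a second order operator in the vector fields $\pa_t,\pa_z,\theta\pa_\theta$. Its coefficients are functions of $(t,z,\rho)$, independent of $N_0$ and $\delta$. Their derivatives of order $k$ are $O(\Gamma^{C_0+k})$, with $C_0$ absolute.
\end{lemma}

\begin{proof}
Write $L=J^{-1}\pa_i(J\mathbf g^{ij}\pa_j)+m$ in the coordinates $(t,z,\rho)$. By \eqref{drho}, $\mathbf g^{tt}=1$ and $\mathbf g^{t\rho}=-c$. On $\rho=0$ the covector $d\rho$ is null, and the corresponding rays are the lines $z={\rm const}$. Hence $\mathbf g^{\rho\rho}$ and $\mathbf g^{\rho z}$ vanish there. Hamilton's equation for the momentum $\xi_1$, which is dual to $\rho$, gives $\pa_\rho\mathbf g^{\rho\rho}=2cN_t/N$ on $\rho=0$. It follows that
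\[
L=-2c\,\pa_\rho\Big(\pa_t+\tfrac12\pa_t\log(Jc)-\frac{N_t}N\rho\pa_\rho\Big)+L'\,,
\]
where $L'$ is a second order operator in $\pa_t,\pa_z,\rho\pa_\rho$. The operator in brackets maps $qW(t,z,N\rho)$ to $qW_t$. The operator $L'$ produces $\cM$, and Proposition \ref{prop:front}$(iii)$ gives the bounds. The nonlinear terms follow from $\pa_1=N\pa_\theta$.
\end{proof}

We now fix
\begin{equation}\label{param}
\Gamma_1:=\Gamma^{C_0+3}\,,\qquad N_0:=\Gamma_1^2\,,\qquad N_1:=\e^{-\nu}\,,\qquad\delta:=N_1^{-2}\,,\qquad\bN(t):=N_0e^{\gamma t}\,.
\end{equation}
Thus $N\asymp\bN$ and $\varsigma\asymp\delta\bN^2$. For $\nu$ large, any fixed negative power of $N_1$ absorbs the loss $\e^{-C}$ hidden in $\preceq$. We write $V=\tO(Y(t))$ if $V$ and each of its derivatives in $(t,z,\theta)$ are $\preceq Y(t)$.

\subsection{Construction of the pulse}
Let $\chi(z)=\chi_0(z/\ell)$, where $0\leq\chi_0\leq1$ is a fixed cut-off supported in $|z|<1/2$, with $\chi_0(0)=1$. We choose a smooth function $P_0(\theta)$, supported in $[-\theta_0,0]$ with $\theta_0=\theta_0(\nu)$, such that $|\pa^kP_0|\lesssim_\nu\Gamma^k$ and
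\begin{equation}\label{P0}
\begin{gathered}
|P_0'|\leq1\,,\qquad P_0'=-1\ \text{ on }[-1,-\Gamma^{-1}]\,,\qquad\int\theta^jP_0\,d\theta=0\ \text{ for }0\leq j\leq\nu+1\,,\\
0\leq P_0\leq2\ \text{ on }[-3,0]\,,\qquad P_0\geq\tfrac12\ \text{ on }[-3,-1]\,.
\end{gathered}
\end{equation}
To obtain the moment conditions, start from a function supported in $[-6,0]$ with the other properties. Take $\phi_j\in C_c^\infty(-1,-1/2)$ with $\int\theta^i\phi_j=\delta_{ij}$ for $i,j\leq\nu+1$, and subtract the appropriate multiples of $\theta_0^{-j-1}\phi_j(\theta/\theta_0)$. For $\theta_0$ large this correction has slope less than one.

Define
\[
S(t,z):=\chi(z)\int_0^t\varsigma(t',z)\,dt'\,,
\]
and let $t_1$ be the first time at which $\max_zS=1-\Gamma^{-1}$. Then $\int_0^{t_1}\delta\bN^2dt\asymp1$. For $\nu$ large this gives
\begin{equation}\label{t1}
\bN(t_1)\asymp\e^{1/2}N_1\,,\qquad\varsigma(t_1,z)\asymp\e\,,\qquad t_1\lesssim\nu\,\e^{-1}\log(1/\e)\,.
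\end{equation}
On $[0,t_1]$ the Burgers equation $P_t+\varsigma PP_\theta=0$ with datum $\chi P_0$ has the smooth solution
\begin{equation}\label{burgers}
P\big(t,z,\theta+S(t,z)P_0(\theta)\big)=\chi(z)P_0(\theta)\,.
\end{equation}
Since $1+SP_0'\geq\Gamma^{-1}$, we have $P=\tO(1)$. We finally set
\[
\mathtt r_0:=1\,,\qquad\mathtt r_k:=k+\tfrac12\quad\text{for }k\geq1\,.
\]

\begin{proposition}[{\bf The pulse}]\label{prop:app}
There is $\wa\in C^\infty([0,t_1]\times\T^4)$, supported in $\{|z|<\ell/2,\ -1<\rho\leq0\}$, with the following properties. For $|\theta|\leq\theta_0$ it equals $\delta qW_{\rm app}$, where $W_{\rm app}=\tO(1)$ and $\pa_\theta W_{\rm app}=P+\tO(\bN^{-1})$. For every $k\geq0$,
\begin{gather}
\|\pa^k\wa\|_{L^\infty}\preceq\delta\bN^k\,,\qquad\|\pa^k\wa\|_{L^\infty_{x_\perp}L^2_{x_1}}\preceq\delta\bN^{k-1/2}\,,\label{app1}\\
\|L\wa-\cN(\wa)\|_{H^k}\preceq\delta^2\bN^{\mathtt r_k}\,.\label{app2}
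\end{gather}
Moreover, for $\nu$ large,
\begin{equation}\label{app3}
\int_0^{t_1}\|\pa\pa_1\wa\|_{L^\infty}\,dt\lesssim\log(1/\e)\,.
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: the linear part.}
Let $\cS(Y)$ be the set of functions whose derivatives of order $k$ are $\lesssim_\nu\Gamma^kY(t)$. Let $\sum_i\rho^i\cM_i$ be the Taylor series of $\cM$ at $\rho=0$. Define $W_0:=\chi\int_0^\theta P_0$ and, for $1\leq j\leq\nu$,
\[
W_j:=\int_t^{\e^{-2}}\!\!\int_0^\theta\sum_{i+l=j-1}N^{-1-i}\,\theta^i\cM_iW_l\;d\theta\,dt\,.
\]
The operators $\cM_i$ preserve the vanishing of the moments in $\theta$. Multiplication by $\theta$ and integration in $\theta$ each destroy one such condition. By induction $W_j$ is supported in $[-\theta_0,0]$, its first $\nu+1-j$ moments vanish, and $W_j\in\cS((\Gamma_1/\bN)^j)$. Here we used that $\int_t^\infty\bN^{-j}\lesssim\e^{-1}\bN(t)^{-j}$.

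Put $W':=W_1+\dots+W_\nu=\tO(\bN^{-1})$. By Taylor's formula
\begin{equation}\label{linres}
(\pa_{t\theta}+N^{-1}\cM)(W_0+W')\in\cS\big((\Gamma_1/\bN)^{\nu+1}\big)\subset\cS(\delta)\,.
\end{equation}

\smallskip
\noindent{\bf Step 2: the nonlinear part.}
Set
\[
V_0:=-\frac12\int_0^t\varsigma P^2\,dt=\tO(\delta\bN^2)\,,\qquad U:=W_0+V_0\,.
\]
Then $U_\theta=P$ and $\pa_{t\theta}V_0+\frac12\varsigma(P^2)_\theta=0$. Let $P_1$ solve
\[
\pa_tP_1+\varsigma(PP_1)_\theta=-\varsigma(PW'_\theta)_\theta-N^{-1}\cM V_0-\cH(U)\,,\qquad P_1|_{t=0}=0\,.
\]
The right hand side is $\tO(\delta\bN)$ and is supported in $[-\theta_0,0]$. Integrating along the characteristics in \eqref{burgers}, we see that the same holds for $P_1$. Hence $V_1:=\int_0^\theta P_1$ is $\tO(\delta\bN)$. It vanishes for $\theta\geq0$ and does not depend on $\theta$ for $\theta\leq-\theta_0$.

Let $W_{\rm app}:=U+W'+V_1$. By \eqref{linres}, for $|\theta|\leq\theta_0$,
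\[
\cB(W_{\rm app})=\tO(\delta)+\tfrac12\varsigma\big((W'_\theta+P_1)^2\big)_\theta+N^{-1}\cM V_1+\cH(W_{\rm app})-\cH(U)\,.
\]
Since $\delta\bN^2\leq1$ we have $W_{\rm app}-U=\tO(\bN^{-1})$, so every term is $\tO(\delta)$.

\smallskip
\noindent{\bf Step 3: conclusion.}
Define $\wa:=\delta q\,\chi_1(\rho)W_{\rm app}$, with a fixed $\chi_1\in C_c^\infty(-1,1)$ equal to one near $0$. The slab $|\theta|\leq\theta_0$ has width $\lesssim_\nu\bN^{-1}$. There the residual is $\tO(\delta^2\bN)$, and each derivative in $(t,x)$ costs a factor $\preceq\bN$. Behind the slab $\wa=\delta q\chi_1(\rho)V_1(t,z)$, and all its derivatives in $(t,x)$ are $\preceq\delta^2\bN$. This proves \eqref{app1} and \eqref{app2}.

By \eqref{drho}, $\|\pa\pa_1\wa\|_{L^\infty}$ is at most $C\sup\varsigma|P_\theta|$ plus a term $\preceq\delta\bN\leq N_1^{-1}$. From $|P_0'|\leq1$ and $1-S(t,z)\geq\Gamma^{-1}+\chi\int_t^{t_1}\varsigma$ we get
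\[
\varsigma|P_\theta|\leq\frac{\chi\varsigma}{1-S}\lesssim\frac{\delta\bN(t)^2}{\Gamma^{-1}+\int_t^{t_1}\delta\bN^2}\,.
\]
Integrating in $t$ gives \eqref{app3}.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{Estimates for the linearized equation}
Define
\[
\kappa(t):=\gamma\Big(\frac\pi2|\cos\Omega_3t|+\frac1{100}\Big)\,,\qquad N_*(t):=N_0\exp\int_0^t\kappa\,.
\]
The mean value of $\kappa$ is $1.01\gamma$. By \eqref{t1},
\begin{equation}\label{Nstar}
\bN\lesssim N_*\leq N_1^{1.01}\qquad\text{on }[0,t_1]\,.
\end{equation}
We have $|b|\leq1+O(\eta)$ and $|\pa_tu|\leq\Omega_3(|\cos\Omega_3t|+O(\eta))$. Comparing with \eqref{gamma}, we see that for $\eta$ small
\begin{equation}\label{rate}
(1+\sqrt\eta)\,\|\pa_ta(t)\|_{L^\infty}\leq2\kappa(t)\,.
\end{equation}
This inequality is the reason for taking $b_3$ close to a square wave.

Let $(\cdot,\cdot)$ be the scalar product of $L^2$, let a dot denote $\pa_t$, and set
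\[
E_k(e):=(\cA^k\dot e,\dot e)+(\cA^{k+1}e,e)\asymp[e]_k^2\,.
\]

\begin{proposition}\label{prop:lin}
$(i)$ For smooth $e$ and $k\geq0$, with the convention $[e]_{-1}=0$,
\begin{equation}\label{Ek}
\dot E_k\leq2(k+1)\kappa E_k+C\e[e]_k[e]_{k-1}+2(\cA^k\dot e,Le)\,.
\end{equation}
$(ii)$ Assume that $e$ has zero Cauchy data and that $\|Le\|_{H^k}\preceq\delta^2N_*^{\mathtt r_k}$ on $[0,t_1]$ for all $k$. Then $[e]_k\preceq\delta^2N_*^{\mathtt r_k}$ on $[0,t_1]$ for all $k$.
\end{proposition}

\begin{proof}
Let $\cA_0=m-\Delta_g$ and $l=i+j+1$. The operator $\cA^i\dot\cA\cA^j$ differs from $\cA_0^{(l-1)/2}\dot\cA\,\cA_0^{(l-1)/2}$ by an operator of order $2l$ and size $O(\e^2)$, plus an operator of order $2l-1$ and size $O(\e)$. Moreover $(\dot\cA\phi,\phi)=\int\dot a\,|\pa_1\phi|^2$ and $\|\pa_1\phi\|_{L^2}^2\leq(1+O(\eta))(\cA_0\phi,\phi)$. Therefore \eqref{rate} yields
\begin{equation}\label{form}
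|(\cA^i\dot\cA\cA^j\phi,\phi)|\leq2\kappa\,(\cA^l\phi,\phi)+C\e\|\phi\|_{H^l}\|\phi\|_{H^{l-1}}\,,
\end{equation}
and the last term is absent if $l=1$. Item $(i)$ follows from \eqref{form} and the identity
\begin{equation}\label{dE}
\dot E_k=(\pa_t(\cA^k)\dot e,\dot e)+(\pa_t(\cA^{k+1})e,e)+2(\cA^k\dot e,Le)\,.
\end{equation}

For $k\geq1$ we improve the rate by means of the modified energy
\[
\widetilde E_k:=E_k+\tfrac12(\cA^{k-1}\dot\cA e,\dot e)=E_k+O\big(\e[e]_k[e]_{k-1}\big)\,.
\]
The derivative of the correction is
\[
\tfrac12(\cA^{k-1}\dot\cA\dot e,\dot e)-\tfrac12(\cA^k\dot\cA e,e)+O\big(\e[e]_k[e]_{k-1}+\e[e]_k\|Le\|_{H^k}\big)\,.
\]
Adding it to \eqref{dE}, the terms of type \eqref{form} have total weight $k+\frac12$ both for $\dot e$ and for $e$. With $\widetilde E_0:=E_0$ we obtain, for all $k\geq0$,
\[
\frac d{dt}\widetilde E_k^{1/2}\leq\mathtt r_k\,\kappa\,\widetilde E_k^{1/2}+C\e[e]_{k-1}+C\|Le\|_{H^k}\,.
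\]
Item $(ii)$ follows by Gronwall's lemma and induction on $k$, since $t_1\leq\e^{-2}$.
\end{proof}

\subsection{Estimates for the nonlinear equation}

\begin{proposition}\label{prop:stab}
Let $\nu$ be large. The solution $w$ of \eqref{eqw} with the Cauchy data of $\wa$ at $t=0$ is smooth on $[0,t_1]$, and there
\begin{equation}\label{stab}
[w-\wa]_0\leq N_1^{-2.97}\,,\qquad[w-\wa]_k\leq N_1^{k-19/6}\,,\quad1\leq k\leq4\,.
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: the wake.}
Let $e_1$ solve $Le_1=\cN(\wa)-L\wa$ with zero data. By \eqref{app2} and Proposition \ref{prop:lin}, $[e_1]_k\preceq\delta^2N_*^{\mathtt r_k}$. By \eqref{agmon}, for $j\geq1$,
\begin{equation}\label{e1}
\|\pa_x^je_1\|_{L^2}\preceq\delta^2N_*^j\,,\qquad
\|\pa_x^je_1\|_{L^2_{x_\perp}L^\infty_{x_1}}\preceq\delta^2N_*^{j+1/4}\,,\qquad
\|\pa_x^je_1\|_{L^\infty}\preceq\delta^2N_*^{j+3/2}\,.
\end{equation}
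The function $e_1$ itself obeys the bounds with $j=1$, and also $\|e_1\|_{L^\infty}\preceq\delta^2N_*^{7/4}$. Note that $\delta N_*^{7/4}\leq1$ by \eqref{Nstar}.

Set $w_1:=\wa+e_1$. Its residual is $R_1:=\cN(w_1)-Lw_1=\cN(\wa+e_1)-\cN(\wa)$. We claim that
\begin{equation}\label{R1}
\|R_1\|_{H^k}\preceq\delta^3N_*^{k+11/4}\,,\qquad0\leq k\leq4\,.
\end{equation}
Indeed $\cN(w)$ is $2\pa_1w\,\pa_1^2w$ plus a combination of $w\pa_1^2w$, $(\pa_1w)^2$ and $w\pa_1w$, with coefficients smooth in $(t,x,w)$. So $\pa_x^kR_1$ is bounded pointwise by products of at least two derivatives of $\wa$ and $e_1$. These products contain at least one factor $e_1$ and have total order at most $k+3$. For products of two factors this stays true if an undifferentiated factor is counted as having order one.

By \eqref{app1} and \eqref{e1}, a product $\pa_x^i\wa\,\pa_x^je_1$ has $L^2$ norm
\[
\preceq\delta N_*^{i-1/2}\,\delta^2N_*^{j+1/4}\leq\delta^3N_*^{k+11/4}\,.
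\]
In all the other products we put one factor $e_1$ in $L^2$ and the remaining factors in $L^\infty$. This gives at most $\delta^4N_*^{k+9/2}\leq\delta^3N_*^{k+11/4}$, and \eqref{R1} is proved.

\smallskip
\noindent{\bf Step 2: the remainder.}
The function $e:=w-w_1$ has zero data and solves
\[
Le=\fa(w)\pa_1^2e+R_2+R_1\,,\qquad R_2:=(\fa(w)-\fa(w_1))\pa_1^2w_1+\cN_1(w)-\cN_1(w_1)\,.
\]
We argue under the bootstrap assumption $\|e\|_{\mathcal C^2}\leq\e^2$. Let $\varpi(t):=\|\pa\pa_1\wa\|_{L^\infty}+\e^2$ and $\Lambda(t):=\e^{-C_1}N_*(t)$. By \eqref{app1} and Step 1, we can fix $C_1\geq1$, independent of $\nu$, so that
\begin{equation}\label{w1}
\begin{gathered}
|w_1|+|\pa w_1|\leq\e^2\,,\qquad|\pa\pa_1w_1|\leq\varpi\,,\qquad|\pa_x^2w_1|\leq\e^2\Lambda\,,\\
|\pa_x^jw_1|\leq\e^2\Lambda^{j-2}\,,\quad3\leq j\leq6\,.
\end{gathered}
\end{equation}
Write $\|\phi\|_\Lambda:=\|\phi\|_{L^2}+\Lambda^{-4}\|\phi\|_{H^4}$ and define
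\[
\cE:=E_0(e)+\Lambda^{-8}E_4(e)+\int\fa(w)\big(|\pa_1e|^2+\Lambda^{-8}|\pa_1\cA^2e|^2\big)\,dx\,.
\]
By interpolation $[e]_k\lesssim\Lambda^k\cE^{1/2}$ for $k\leq4$.

We apply the Moser product and composition estimates in the variable $\Lambda x$, and use \eqref{w1}. This gives
\begin{gather*}
\|R_2\|_\Lambda\lesssim\varpi\,\cE^{1/2}\,,\qquad\|\fa(w)-\fa(w_1)\|_\Lambda\lesssim\cE^{1/2}\,,\qquad\|\fa(w)-\fa(w_1)\|_{C^1}\lesssim\e^2\,,\\
|\fa(w)|\lesssim\e^2\,,\qquad|\pa\fa(w)|\lesssim\varpi\,,\qquad|\pa_x^j\fa(w_1)|\lesssim\varpi\Lambda^{j-1}\,,\quad1\leq j\leq4\,.
\end{gather*}
The commutator $[\cA^2,\fa(w)\pa_1^2]e$ is a combination, with bounded coefficients, of terms $\pa_x^j\fa(w)\,\pa_x^le$ with $j\leq4$, $l\leq5$ and $j+l\leq6$. For the part $\fa(w_1)$ we put $\pa_x^j\fa(w_1)$ in $L^\infty$. For the part $\tilde\fa:=\fa(w)-\fa(w_1)$, the Gagliardo-Nirenberg inequality gives the bound $\|\tilde\fa\|_{C^1}\|e\|_{H^5}+\|\tilde\fa\|_{H^4}\|e\|_{C^2}$. Hence
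\[
\Lambda^{-4}\big\|[\cA^2,\fa(w)\pa_1^2]e\big\|_{L^2}\lesssim\varpi\,\cE^{1/2}\,.
\]

We now use \eqref{Ek} with $k=0$ and $k=4$. After this commutation and one integration by parts, the contribution of $\fa(w)\pa_1^2e$ cancels the derivative of the integral in $\cE$, up to $O(\varpi\cE)$. The weight $\Lambda^{-8}$ lowers the rate $10\kappa$ of $E_4$ to $2\kappa$. Also $\e\Lambda^{-8}[e]_4[e]_3\lesssim\e^2\cE$. Therefore
\[
\frac d{dt}\cE^{1/2}\leq(\kappa+C\varpi)\,\cE^{1/2}+C\|R_1\|_\Lambda\,.
\]
By \eqref{app3} we have $\exp\big(C\int_0^{t_1}\varpi\big)\preceq1$. Gronwall's lemma and \eqref{R1} give
\[
[e]_k\preceq\delta^3N_*^{k+11/4}\leq N_1^{k-3.18}\,,\qquad0\leq k\leq4\,.
\]
For $\nu$ large, \eqref{agmon} yields $\|e\|_{\mathcal C^2}\leq N_1^{-1/6}\leq\e^3$. This closes the bootstrap, and the solution extends to $[0,t_1]$.

Finally $[e_1]_0\preceq N_1^{-2.99}$ and $[e_1]_k\preceq N_1^{k-3.45}$ for $1\leq k\leq4$. Since $w-\wa=e_1+e$, we obtain \eqref{stab}.
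\end{proof}

\section{Proof of the main results}\label{sec:proof}

\noindent{\bf Proof of Theorem \ref{main}.}
We first take $d=4$, and we may assume that $s$ is an integer. Let $(\psi_0,\psi_1)$ be the Cauchy data of $\e u+\wa$ at $t=0$. By \eqref{app1} we have $[\wa(0)]_s\preceq\delta N_0^{s+1}\preceq\e^{2\nu}$. So, for $\nu$ large depending on $s$, these data have norm $O(\e)$ in $H^{s+1}\times H^s$. By \eqref{t1}, after dividing $\e$ by a constant, the theorem reduces to the next lemma.

\begin{lemma}[{\bf Breakdown}]
Let $\tau:=\e^{21}$. For $\nu$ large and $\e$ small, equation \eqref{eqw} has no solution in $C^2([0,t_1+\tau]\times\T^4)$ with the Cauchy data of $\wa$.
\end{lemma}

\begin{proof}
Suppose that $w$ is such a solution. By Lemma \ref{lem:uniq} it agrees on $[0,t_1]$ with the solution of Proposition \ref{prop:stab}. Write $w=\delta qW$ in the coordinates $(t,z,\theta)$, so that $\cB(W)=0$. On $[t_1,t_1+\tau]$ we have $N\asymp\e^{1/2}N_1$ and $\varsigma\asymp\e$.

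\smallskip
\noindent{\bf Step 1: the profile at time $t_1$.}
Let $z_*$ be a maximum point of $S(t_1,\cdot)$, and $r_1:=\Gamma^{-3}$. Since $|\pa_zS|\lesssim\Gamma$, we have $S(t_1,z)\geq1-2\Gamma^{-1}$ for $|z-z_*|\leq r_1$. In particular $\chi(z)\gtrsim1$ there.

For these $z$, by \eqref{P0}, the increasing map $\theta\mapsto\theta+SP_0(\theta)$ sends $-3$ to a point $\leq-1$ and $-1$ to a point $\geq-3\Gamma^{-1}$. Hence \eqref{burgers} gives
\begin{equation}\label{step}
P(t_1,z,\theta)\gtrsim1\ \text{ on }[-1,-3\Gamma^{-1}]\,,\qquad P(t_1,z,\theta)\geq0\ \text{ on }[-1,\infty)\,.
\end{equation}

\smallskip
\noindent{\bf Step 2: the region ahead of the front.}
Let $w^\flat$ solve \eqref{eqw} with the Cauchy data of $w-\wa$ at time $t_1$. By \eqref{stab}, \eqref{agmon}, \eqref{tame} and a bootstrap, $w^\flat$ is smooth on $[t_1,t_1+\tau]$ and
\begin{equation}\label{flat}
|w^\flat|\leq N_1^{-2-1/20}\,,\qquad|\pa w^\flat|\leq N_1^{-1-1/20}\,,\qquad\|w^\flat\|_{\mathcal C^2}\leq N_1^{-1/20}\,.
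\end{equation}
Put $\epsilon_1:=N_1^{-1-1/30}$ and consider the region
\[
\mathcal D:=\big\{t_1\leq t\leq t_1+\tau\,,\ \ |x-x(t_1,z_*)|\leq5\tau-2(t-t_1)\,,\ \ \rho\geq\epsilon_1(t-t_1)\big\}\,.
\]
It lies in our chart because $\tau\ll\ell$. On its bottom face $w$ and $w^\flat$ have the same data. On the last face the outer conormal is $\epsilon_1dt-d\rho$, and the principal symbol of $L-\fa(w^\flat)\pa_1^2$ at this covector is
\[
\epsilon_1^2+2c\,\epsilon_1+\mathbf g^{\rho\rho}-\fa(w^\flat)\,.
\]
Since $g$ does not depend on $x_1$, we have $\pa_\rho\mathbf g^{\rho\rho}=-\pa_1a$, so $|\mathbf g^{\rho\rho}|\lesssim\e\epsilon_1$ on this face. By \eqref{flat}, $|\fa(w^\flat)|\ll\epsilon_1$. The conormal is thus timelike, and its product with $dt$ is $\epsilon_1+c>0$. The other faces are clearly admissible, so Lemma \ref{lem:uniq} gives $w=w^\flat$ in $\mathcal D$.

Let $\lambda:=\e^{23}$. For $\nu$ large we deduce
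\begin{equation}\label{quiet}
|W|+|W_\theta|\preceq N_1^{-1/20}\qquad\text{for }\ t_1\leq t\leq t_1+\tau\,,\ \ |z-z_*|\leq r_1\,,\ \ \lambda/2\leq\theta\leq\lambda\,.
\end{equation}
At $t=t_1$ and for $|\theta|\leq\lambda$, Proposition \ref{prop:app} and \eqref{flat} give
\begin{equation}\label{init}
|W_\theta-P|\preceq N_1^{-1/20}\,,\qquad|W|+|\pa_{t,z,\theta}W|\preceq N_1^{1-1/20}\,.
\end{equation}

\smallskip
\noindent{\bf Step 3: the test function.}
Let $\Theta\geq0$ be a $C^2$ function supported in $[-1,1]$, with $\Theta(\theta)=(1+\theta)^6$ on $[-1,1/2]$. For $t_1\leq t\leq t_1+\tau$ define
\[
\phi:=\Big(1-\frac{t-t_1}\tau\Big)\chi_0\Big(\frac{z-z_*}{r_1}\Big)\,,\qquad\zeta:=\phi^6\,\Theta(\theta/\lambda)\,,\qquad
\cG:=\int_{\theta<\lambda/2}\varsigma\,W_\theta^2\,\zeta_\theta\,.
\]
Integrals are taken in $(t,z,\theta)$, and $0\leq\cG<\infty$. We multiply $\cB(W)=0$ by $\zeta$ and integrate by parts:
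\begin{equation}\label{ident}
\int_{t=t_1}W_\theta\,\zeta+\frac12\int\varsigma\,W_\theta^2\,\zeta_\theta=-\int W_\theta\,\zeta_t+\int\big(N^{-1}\cM W+\cH(W)\big)\zeta\,.
\end{equation}
We move all derivatives in $\cM$, and the outer derivative in \eqref{H}, onto $\zeta$. By \eqref{init} the resulting boundary terms at $t=t_1$ are $\preceq N_1^{-1/20}$. By \eqref{quiet} the same holds for all integrals over $\theta\geq\lambda/2$.

By \eqref{step} and \eqref{init}, and since $\Gamma^{-1}=\e\lambda$, the first term of \eqref{ident} is at least $c_0\lambda r_1^3$, with $c_0>0$ independent of $\e$. By Young's inequality,
\[
\Big|\int_{\theta<\lambda/2}W_\theta\,\zeta_t\Big|\leq\frac14\cG+\int_{\theta<\lambda/2}\frac{\zeta_t^2}{\varsigma\,\zeta_\theta}
\leq\frac14\cG+C\frac{\lambda^2r_1^3}{\e\tau}=\frac14\cG+C\e\lambda r_1^3\,.
\]

It remains to bound the last integral of \eqref{ident} over $-\lambda<\theta<\lambda/2$. Put $\mathtt w:=1+\theta/\lambda$. We have $|\tA|\lesssim\delta|W|$, $|\tA_w|\lesssim1$ and $\delta N\leq N_1^{-1}$. Hence this contribution is
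\[
\preceq N_1^{-1}\int\Big(|W|\phi^4\mathtt w^4+\big(|W||W_\theta|+W_\theta^2\big)\phi^6\mathtt w^5\Big)\,.
\]
From $W(\theta)^2\leq2W(\lambda/2)^2+3\lambda\int_\theta^{\lambda/2}W_\theta^2$ and Fubini's theorem we get the Hardy inequality
\[
\int_{-\lambda}^{\lambda/2}W^2\mathtt w^4\,d\theta\lesssim W(\lambda/2)^2+\int_{-\lambda}^{\lambda/2}W_\theta^2\,\mathtt w^5\,d\theta\,.
\]
Together with $|W|\phi^4\leq\phi^2+W^2\phi^6$ and \eqref{quiet}, it shows that the contribution is $\preceq N_1^{-1}(1+\cG)$.

Collecting the estimates in \eqref{ident}, we arrive at
\[
c_0\lambda r_1^3+\tfrac14\cG\leq C\e\lambda r_1^3+\e^{-C}N_1^{-1/20}(1+\cG)\,.
\]
Here $N_1=\e^{-\nu}$, while $C$, $\lambda$ and $r_1$ do not depend on $\nu$. The inequality is therefore false for $\nu$ large and $\e$ small.
\end{proof}

For $d>4$ we take the product of $g$ with the flat metric of $\T^{d-4}$, and the same $F$ and the same data. Lemma \ref{lem:uniq} applies in $[0,t_1]\times\T^d$ and in $\mathcal D\times\T^{d-4}$. In Step 3 we also integrate over $\T^{d-4}$, which removes the additional part of the Laplacian. The proof is otherwise unchanged. \qed

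\medskip
\noindent{\bf Proof of Theorem \ref{lower}.}
Let $m$ be as in Lemma \ref{lem:div}, and let the data satisfy \eqref{data}. Let $\psi^{(1)}$ solve the linear equation, with the data projected on the eigenvalues $\lambda_j\leq N^2$. Then $[\psi^{(1)}]_s\lesssim\e$ and $[\psi-\psi^{(1)}]_{s-1}\lesssim\e/N$ at $t=0$.

Let $f_2$ be the quadratic part of $f$. The function $f_2(\psi^{(1)})$ is a sum of $O(N^{2d})$ terms $e^{\ii\Omega t}f_\Omega(x)$, with $\Omega=\pm\Lambda_i\pm\Lambda_j$ and $\|f_\Omega\|_{H^{s-1}}\lesssim\e^2$. Define
\[
\psi^{(2)}:=-\sum e^{\ii\Omega t}(m-\Delta_g-\Omega^2)^{-1}f_\Omega\,.
\]
By Lemma \ref{lem:div}, $[\psi^{(2)}]_s\lesssim\e^2N^{C}$ for all $t$. Choose $N\asymp\e^{-\varkappa}$, with $0<\varkappa\leq1/2$ so small that $N^C\lesssim\e^{-1/2}$. Then $\psi^{(1)}+\psi^{(2)}$ is $O(\e)$ in the norm $[\,\cdot\,]_s$, and it solves \eqref{KG} up to an error $O(\e^{5/2})$ in $H^{s-1}$.

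Let $e:=\psi-\psi^{(1)}-\psi^{(2)}$. We commute its equation with $(m-\Delta_g)^{(s-1)/2}$ and use the standard energy estimate, recalling that $s-1>d/2+1$. As long as $[e]_{s-1}\leq\e$, this gives
\[
[e(t)]_{s-1}\lesssim\e^{1+\varkappa}+\int_0^t\big(\e\,[e]_{s-1}+\e^{5/2}\big)\,dt'\,.
\]
Hence $[e(t)]_{s-1}\lesssim\e^{1+\varkappa}e^{C\e t}$, which is smaller than $\e/2$ for $t\leq\frac\varkappa{2C}\e^{-1}\log(1/\e)$. The continuation criterion of Section \ref{sec:fun} concludes the proof. \qed

\end{document}
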